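\documentclass[letterpaper]{article}

\usepackage[letterpaper,left=1in,right=1in,top=1.5in,bottom=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks]{hyperref}

\newcommand{\Ascr}{\mathcal{A}}
\newcommand{\Escr}{\mathcal{E}}
\newcommand{\Iscr}{\mathcal{I}}
\newcommand{\Kscr}{\mathcal{K}}
\newcommand{\Lscr}{\mathcal{L}}
\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Pscr}{\mathcal{P}}
\newcommand{\Sscr}{\mathcal{S}}
\newcommand{\Uscr}{\mathcal{U}}
\newcommand{\Vscr}{\mathcal{V}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fl}{\mathrm{Fl}}
\renewcommand{\geq}{\geqslant}
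\renewcommand{\leq}{\leqslant}
\newcommand{\we}{\simeq}
\newcommand{\iso}{\cong}
\newcommand{\df}[1]{\textbf{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{Lines on hypersurfaces and Hodge-de Rham degeneration for Calabi-Yau
varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    \noindent
    We show that in every characteristic $p$ there are Calabi-Yau varieties and
    Fano varieties which lift to the Witt vectors and whose Hodge-de Rham
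    spectral sequences do not degenerate. Petrov had found liftable varieties
    without degeneration among quotients by finite group schemes. Our
    Calabi-Yau examples are simply connected and classical: in characteristic
    $2$, one can take the variety of lines on a general quartic in $\PP^9$. We
    show that Kodaira vanishing fails for such varieties of lines, and Serre
    duality converts this failure into a non-zero differential.

    \paragraph{Mathematics Subject Classification 2020.}
    14F40, 14F17, 14G17, 14J32, 14J45.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $X$ be
a smooth projective variety over $k$. The theorem of Deligne and
Illusie~\cite{deligne-illusie} says that if $X$ lifts to $W_2(k)$ and
$\dim X\leq p$, then the Hodge-de Rham spectral sequence
\begin{equation}\label{eq:hdr}
    \E_1^{i,j}=\H^j(X,\Omega^i_X)\Rightarrow\H^{i+j}_{\dR}(X/k)
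\end{equation}
degenerates at the $\E_1$-page. Under the same hypotheses $X$ satisfies Kodaira
vanishing: $\H^i(X,\omega_X\otimes\Lscr)=0$ for $i>0$ and $\Lscr$ ample.

We call $X$ \df{liftable} if it is the special fiber of a smooth projective
$W(k)$-scheme. Deligne and Illusie asked whether their bound on the dimension
is needed, and Petrov~\cite{petrov-nondecomposability} showed that it is by
constructing a liftable variety of dimension $p+1$ for which~\eqref{eq:hdr}
does not degenerate. His example is the quotient of a complete intersection by
a finite group scheme. For other recent examples of non-degeneration,
see~\cite{cheng}.

The case of trivial canonical bundle is of particular interest, since
degeneration is then a hypothesis of the unobstructedness theorem of Brantner
and Taelman~\cite[Theorem~A]{brantner-taelman}. We call $X$
\df{Calabi-Yau} if $\omega_X\iso\Oscr_X$ and $\H^i(X,\Oscr_X)=0$ for
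$0<i<\dim X$. For these varieties, and for Fano varieties, there are positive
results with no bound on the dimension. Petrov~\cite{petrov-decomposition}
proves degeneration for quasi-$F$-split varieties, which by work of
Yobuko~\cite{yobuko} include the Calabi-Yau varieties of finite height.
Ishizuka and Yoshikawa~\cite{ishizuka-yoshikawa} prove it for complete
intersections in toric varieties and for several other families of Calabi-Yau
and Fano varieties.

The familiar pathological varieties in these two classes do not lift. This is
proved by Ekedahl~\cite{ekedahl} for the Calabi-Yau threefolds of Hirokado and
Schr\"oer, already modulo $p^2$. The counterexamples to Kodaira vanishing of
Lauritzen and Rao~\cite{lauritzen-rao} and the Fano counterexamples of
Totaro~\cite{totaro} are built from Frobenius twists; see
Zdanowicz~\cite{zdanowicz} for the non-liftability of the latter.

\begin{question}\label{q:main}
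    Does the Hodge-de Rham spectral sequence degenerate for liftable Calabi-Yau
    varieties of every dimension? Does it degenerate for liftable Fano
    varieties?
\end{question}

We show that both answers are negative in every characteristic. The examples
come from the scheme $F$ of lines on a hypersurface of degree $d$ in $\PP^n$.
We say that $F$ is a \df{variety of lines of type $(d,n)$} if it is smooth of
the expected dimension $2n-3-d$, as it is for a general hypersurface when this
number is non-negative. Such an $F$ is liftable, and
$$\omega_F\iso\Oscr_F\left(\tbinom{d+1}{2}-n-1\right),$$
where $\Oscr_F(1)$ is the Pl\"ucker line bundle.

\begin{theorem}\label{thm:main}
    For every $N\geq 4p^2-5$, there is a liftable, simply connected Calabi-Yau
    variety over $k$ of dimension $N$ and Picard number $1$ whose Hodge-de Rham
    spectral sequence does not degenerate at the $\E_1$-page. Moreover, if
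    $$d\geq 2p,\qquad p\nmid d+1,\qquad n+1=\tbinom{d+1}{2},$$
    then every variety of lines of type $(d,n)$ is such an example, with
    $N=d^2-5$.
\end{theorem}

The proof does not compute the Hodge or de Rham cohomology. When $\omega_X$ is
trivial, a dimension count and Serre duality show that degeneration splits
$\Oscr$ off the de Rham complex, and such a splitting implies Kodaira
vanishing. This criterion is due to Ishizuka and
Yoshikawa~\cite{ishizuka-yoshikawa}, who build on~\cite{petrov-decomposition}.
The new input is the following non-vanishing theorem.

\begin{theorem}\label{thm:kodaira}
    Let $a\geq 1$, and suppose that $d\geq 2ap$, that $p\nmid d+1$, and that
    $n\geq d+2a+1$. If $F$ is a variety of lines of type $(d,n)$, then
    $$\H^{2a-1}(F,\Oscr_F(d-ap))\neq 0.$$
    In particular, Kodaira vanishing fails for $F$ if
    $n+1\geq\binom{d+1}{2}$.
\end{theorem}

\begin{example}
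    Let $p=2$ and let $F$ be the variety of lines on a general quartic in
    $\PP^n$. Then, $\H^1(F,\Oscr_F(2))\neq 0$ for all $n\geq 7$. For $n=8$, we
    get a $9$-fold with ample canonical bundle and
    $\H^1(F,\omega_F^{\otimes 2})\neq 0$. For $n=9$, we get a Calabi-Yau
    $11$-fold for which~\eqref{eq:hdr} does not degenerate. For $n\geq 10$, the
    variety $F$ is Fano.
\end{example}

The second half of Question~\ref{q:main} is settled by blowing up.

\begin{corollary}\label{cor:fano}
    There is a liftable Fano variety over $k$ of dimension $4p^2-3$ and Picard
    number $1$ for which Kodaira vanishing fails. There is a liftable Fano
    variety over $k$ of dimension $4p^2-1$ whose Hodge-de Rham spectral
    sequence does not degenerate at the $\E_1$-page.
\end{corollary}

Section~\ref{sec:lines} collects what we need about varieties of lines. The
theorems and the corollary are proved in Section~\ref{sec:proofs}, which
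includes a direct proof of the criterion of Ishizuka and Yoshikawa.

\begin{remark}
    We compute the cohomology of $\Oscr_F(t)$ from the Koszul complex on the
    Grassmannian, as Debarre and Manivel~\cite{debarre-manivel} do in
    characteristic $0$. As in~\cite{lauritzen-rao} and~\cite{totaro}, the
    unexpected classes come from the failure of Bott's theorem in characteristic
    $p$. The bundle responsible here is the dual of a symmetric power. Unlike a
    Frobenius twist, it is defined over $\ZZ$, which is why the examples lift.
\end{remark}

\section{Varieties of lines}\label{sec:lines}

Let $V$ be a $k$-vector space of dimension $n+1$, let $\PP^n$ be the space of
lines in $V$, and let $G$ be the Grassmannian of $2$-dimensional subspaces of
$V$. Write $\Sscr$ for the tautological subbundle on $G$ and
$\Oscr_G(1)=\det\Sscr^\vee$. We have $\dim G=2n-2$ and
$\omega_G\iso\Oscr_G(-n-1)$. By Kempf vanishing~\cite{kempf} and Serre duality,
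\begin{equation}\label{eq:acm}
    \H^i(G,\Oscr_G(t))=0\qquad\text{for $0<i<2n-2$ and all $t\in\ZZ$.}
\end{equation}

Fix $d\geq 4$ and set $\Escr=\Sym^d(\Sscr^\vee)$. This bundle has rank $d+1$
and determinant $\Oscr_G(\binom{d+1}{2})$. A form $f\in\Sym^d(V^\vee)$ defines
a section of $\Escr$ whose zero scheme $F$ is the scheme of lines on the
hypersurface $f=0$. If $2n-3-d\geq 0$ and $f$ is general, then $F$ is non-empty
and smooth of dimension $2n-3-d$. This holds in every characteristic;
see~\cite[Theorem~V.4.3]{kollar}. For a variety of lines $F$, the Koszul complex
\begin{equation}\label{eq:koszul}
    0\rightarrow\Lambda^{d+1}\Escr^\vee\rightarrow\cdots\rightarrow
    \Lambda^2\Escr^\vee\rightarrow\Escr^\vee\rightarrow\Oscr_G\rightarrow
    \Oscr_F\rightarrow 0
\end{equation}
is exact.

By a \df{linear section of codimension $m$} we mean a transverse intersection
$X$ of $F$ with $m\geq 0$ Pl\"ucker hyperplanes. These exist by Bertini's
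theorem. Thus, $X$ is the zero scheme of a section of
$\Escr\oplus\Oscr_G(1)^{\oplus m}$, and
\begin{equation}\label{eq:adjunction}
    \dim X=2n-3-d-m,\qquad
    \omega_X\iso\Oscr_X\left(\tbinom{d+1}{2}+m-n-1\right).
\end{equation}
Every such $X$ is liftable. Indeed, lift the coefficients of $f$ and of the
hyperplanes to $W(k)$. The resulting projective scheme is smooth over $W(k)$
along its special fiber by the Jacobian criterion, and hence everywhere.

Let $Y=\Hom(k^2,V)$ and let $Y^\circ\subseteq Y$ be the open set of injective
maps. Its complement has dimension $n+2$, and so codimension $n$. The map
$Y^\circ\rightarrow G$ is the $\GL_2$-torsor of frames of $\Sscr$. Each
representation $U$ of $\GL_2$ gives a vector bundle $\Uscr$ on $G$, the
standard representation giving $\Sscr$. We say that $\Uscr$ has
\df{weight $w$} if a scalar $\lambda$ acts on $U$ by $\lambda^w$. For example,
$\Lambda^j\Escr^\vee(t)$, by which we always mean
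$(\Lambda^j\Escr^\vee)\otimes\Oscr_G(t)$, has weight $jd-2t$.

\begin{lemma}\label{lem:weight}
    If $\Uscr$ has weight $w>0$, then $\H^i(G,\Uscr)=0$ for $i\leq n-2$.
\end{lemma}

\begin{proof}
    Consider the descent spectral sequence
    $$\H^r\left(\GL_2,U\otimes\H^s(Y^\circ,\Oscr)\right)\Rightarrow
    \H^{r+s}(G,\Uscr).$$
    Since $Y$ is an affine space and $Y\setminus Y^\circ$ has codimension $n$,
    we have $\H^s(Y^\circ,\Oscr)=0$ for $1\leq s\leq n-2$ and
    $\H^0(Y^\circ,\Oscr)=\Sym(k^2\otimes V^\vee)$. The central
    $\GG_m$ acts on $U\otimes\Sym(k^2\otimes V^\vee)$ with strictly positive
    weights, so this representation has no cohomology in any degree.
\end{proof}

We will also use the variety $\Fl$ of pairs consisting of a line in $\PP^n$ and
a point on it, with its projections
$$\PP^n\xleftarrow{\ \rho\ }\Fl\xrightarrow{\ \pi\ }G.$$
Write $h$ and $H$ for the pullbacks of the hyperplane classes of $\PP^n$ and
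$G$. There is an exact sequence
\begin{equation}\label{eq:flag}
    0\rightarrow\Oscr(-h)\rightarrow\pi^*\Sscr\rightarrow\Oscr(h-H)\rightarrow 0.
\end{equation}
The map $\pi$ is a $\PP^1$-bundle with $\omega_\pi\iso\Oscr(H-2h)$. The map
$\rho$ is the $\PP^{n-1}$-bundle of lines in $T_{\PP^n}(-1)$, with tautological
subbundle $\Oscr(h-H)$. Hence,
\begin{equation}\label{eq:push}
    \R\rho_*\Oscr(rH)\we(\Sym^r\Omega^1_{\PP^n})(2r)\qquad\text{for $r\geq 0$.}
\end{equation}

\begin{lemma}\label{lem:transfer}
    For $t\geq 0$ and all $i$, we have
    $\H^i(G,\Escr^\vee(t))\iso
    \H^{i+1}\left(\PP^n,(\Sym^{t+1}\Omega^1_{\PP^n})(2t-d)\right)$.
\end{lemma}

\begin{proof}
    Since $\R\pi_*\Oscr(dh)\we\Escr$, relative duality gives
    $\R\pi_*\Oscr(H-(d+2)h)\we\Escr^\vee[-1]$. So the left side is
    $\H^{i+1}(\Fl,\Oscr((t+1)H-(d+2)h))$. Now apply~\eqref{eq:push}.
\end{proof}

\begin{proposition}\label{prop:geometry}
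    Let $X$ be a linear section of codimension $m$ of a variety of lines of
    type $(d,n)$, where $d\geq 4$ and $n+1\geq\binom{d+1}{2}+m$. Then, $X$ is
    connected and simply connected, and $\Pic(X)\iso\ZZ$. If
    $n+1=\binom{d+1}{2}+m$, then $X$ is a Calabi-Yau variety of dimension
    $d^2-5+m$.
\end{proposition}

\begin{proof}
    The equations of $X$ pull back to $d+1+m$ homogeneous polynomials on $Y$.
    Let $C$ be the subscheme they define in the projective space of $Y$, and
    let $C^\circ\subseteq C$ be the open set coming from $Y^\circ$. Then,
    $C^\circ$ is a $\PGL_2$-torsor over $X$, so it has the expected dimension
    $2n-d-m$. The complement has dimension at most $n+1$, and
    $$(2n-d-m)-(n+1)\geq\tbinom{d}{2}-2\geq 4.$$
    Thus, $C$ is a complete intersection and $C\setminus C^\circ$ has
    codimension at least $4$ in $C$.

    We use two results of Grothendieck~\cite[Expos\'es X--XII]{sga2}. A
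    complete intersection of dimension at least $3$ in projective space is
    connected and simply connected with Picard group $\ZZ$. Removing a closed
    set of codimension at least $4$ from a local complete intersection changes
    neither its finite \'etale covers nor its Picard group. So $C^\circ$ is
    connected and simply connected, and $\Pic(C^\circ)\iso\ZZ$. As $\PGL_2$ is
    connected, $X$ is connected and simply connected. As every unit on $\PGL_2$
    is constant, $\Pic(X)$ injects into $\Pic(C^\circ)$. This proves the first
    assertion.

    Now let $n+1=\binom{d+1}{2}+m$. By~\eqref{eq:adjunction}, $\omega_X$ is
    trivial and $\dim X=d^2-5+m$. The Koszul resolution of $\Oscr_X$ on $G$ is
    made of the bundles $\Lambda^j\Escr^\vee(-s)$ with $0\leq j\leq d+1$ and
    $0\leq s\leq m$. Its two ends are $\Oscr_G$ and $\omega_G$, which
    contribute to the cohomology of $\Oscr_X$ only in degrees $0$ and $\dim X$.
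    We claim that all the other bundles have no cohomology.

    Serre duality exchanges $(j,s)$ with $(d+1-j,m-s)$, so we may assume that
    $j\leq(d+1)/2$ and $(j,s)\neq(0,0)$. In particular, $d+1-j\geq 3$.
    By~\eqref{eq:flag}, the pullback of $\Lambda^j\Escr^\vee(-s)$ to $\Fl$ is
    filtered by line bundles $\Oscr(-xh+y(h-H))$, where $x+y=jd+2s$ and $y-s$
    is a sum of $j$ distinct integers between $0$ and $d$. Hence,
    $$0\leq y\leq m+\tbinom{d+1}{2}-\tbinom{d+1-j}{2}\leq n-2.$$
    If $y>0$, then the line bundle has no cohomology on the fibers of $\rho$.
    If $y=0$, then $(j,s)=(1,0)$ and the line bundle is
    $\rho^*\Oscr_{\PP^n}(-d)$, which has no cohomology since $d\leq n$. The
    claim follows because $\R\pi_*\Oscr_{\Fl}\we\Oscr_G$.
\end{proof}

\section{Proofs}\label{sec:proofs}

We begin with the class that causes Kodaira vanishing to fail. The cohomology
of symmetric powers of $\Omega^1_{\PP^n}$ in characteristic $p$ is studied by
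Raicu and VandeBogert in~\cite{raicu-vandebogert}. We need only the following
statement, for which there is an explicit cocycle.

\begin{lemma}\label{lem:class}
    Let $a\geq 1$ and $c\geq 0$, and suppose that $p\nmid c+1$ and
    $n\geq ap+1$. Then,
    $$\H^{2a+1}\left(\PP^n,(\Sym^{c+ap+1}\Omega^1_{\PP^n})(c)\right)\neq 0.$$
\end{lemma}

\begin{proof}
    Set $r=c+ap+1$ and $\Vscr=V^\vee\otimes\Oscr_{\PP^n}(-1)$, and consider the
    Euler sequence
    $$0\rightarrow\Omega^1_{\PP^n}\rightarrow\Vscr\xrightarrow{\epsilon}
    \Oscr_{\PP^n}\rightarrow 0.$$
    Let $\GG_a$, with coordinate $u$, act on the sheaf of algebras
    $\Sym\Vscr$ by $v\mapsto v+\epsilon(v)u$ for $v\in\Vscr$. Locally,
    $\Sym\Vscr\iso(\Sym\Omega^1_{\PP^n})[z]$ with the action $z\mapsto z+u$.
    The regular representation $k[z]$ has invariants $k$ and no higher
    cohomology. So the standard cochain complex
    $$\Sym\Vscr\rightarrow(\Sym\Vscr)[u_1]\rightarrow(\Sym\Vscr)[u_1,u_2]
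    \rightarrow\cdots$$
    is a resolution of $\Sym\Omega^1_{\PP^n}$. It is graded if we place $\Vscr$
    and the $u_i$ in degree $1$.

    Take the part of degree $r$ and twist by $\Oscr_{\PP^n}(c)$. Each term is
    then a sum of line bundles $\Oscr_{\PP^n}(c-i)$ with $0\leq i\leq r$. These
    have no higher cohomology, because $c-r=-ap-1\geq-n$. It follows that
    $\H^*(\PP^n,(\Sym^r\Omega^1_{\PP^n})(c))$ is the part of degree $r$ of
    $\H^*(\GG_a,M)$, where
    $$M=\H^0\left(\PP^n,(\Sym\Vscr)(c)\right)
    =\bigoplus_{i=0}^c\Sym^i(V^\vee)\otimes\Sym^{c-i}(V^\vee).$$
    Concretely, $M$ is the space of forms of degree $c$ in variables
    $x_0,\ldots,x_n,y_0,\ldots,y_n$. It is graded by the degree in the $y_i$,
    and the action fixes $x_i$ and sends $y_i$ to $y_i+ux_i$.

    Define cochains with values in $M$ and in $k$, respectively, by
    $$\eta(u)=\frac{(y_0+ux_0)^{c+1}-y_0^{c+1}}{x_0},\qquad
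    \beta(u_1,u_2)=\frac{(u_1+u_2)^p-u_1^p-u_2^p}{p},$$
    where the second polynomial is computed over $\ZZ$ and then reduced modulo
    $p$. Both are cocycles, since their numerators are coboundaries. They have
    degrees $c+1$ and $p$ for the grading. So $\eta\cup\beta^{\cup a}$ defines
    a class in the part of degree $r$ of $\H^{2a+1}(\GG_a,M)$.

    Evaluation at the fixed point $x=0$, $y=(1,0,\ldots,0)$ is an equivariant
    map $M\rightarrow k$. It sends our class to
    $(c+1)\,u\cup\beta^{\cup a}\in\H^{2a+1}(\GG_a,k)$. Restrict to the subgroup
    $\FF_p\subseteq\GG_a(k)$. There $u$ is a non-zero class of cohomological
    degree $1$, and $\beta$ is, up to sign, the class of the non-split
    extension $W_2(\FF_p)=\ZZ/p^2$. Multiplication by a non-zero element of
    $\H^2(\ZZ/p,k)$ is injective on $\H^*(\ZZ/p,k)$. Since $p\nmid c+1$, our
    class is non-zero.
\end{proof}

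\begin{proof}[Proof of Theorem~\ref{thm:kodaira}]
    Set $t=d-ap$ and $c=2t-d=d-2ap$. Then, $c\geq 0$, $p\nmid c+1$, and
    $t+1=c+ap+1$. By Lemmas~\ref{lem:transfer} and~\ref{lem:class},
    $$\H^{2a}(G,\Escr^\vee(t))\neq 0.$$
    Let $\Iscr$ be the ideal sheaf of $F$ in $G$ and let $\Kscr$ be the kernel
    of $\Escr^\vee\rightarrow\Iscr$. By~\eqref{eq:koszul}, the group
    $\H^{2a}(G,\Kscr(t))$ has a filtration whose graded pieces are subquotients
    of
    $$\H^{2a+j-2}(G,\Lambda^j\Escr^\vee(t)),\qquad 2\leq j\leq d+1.$$
    These bundles have weight $jd-2t\geq 2ap>0$, and
    $2a+j-2\leq 2a+d-1\leq n-2$. So $\H^{2a}(G,\Kscr(t))=0$ by
    Lemma~\ref{lem:weight}, and $\H^{2a}(G,\Escr^\vee(t))$ injects into
    $\H^{2a}(G,\Iscr(t))$. By~\eqref{eq:acm}, the latter group is isomorphic to
    $\H^{2a-1}(F,\Oscr_F(t))$, which is therefore non-zero. Finally, if
    $n+1\geq\binom{d+1}{2}$, then $\omega_F^{-1}(t)$ is ample.
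\end{proof}

We turn to the de Rham complex. For a smooth $k$-variety $X$, let
$\varphi:X\rightarrow X'$ be the relative Frobenius and let
$\Ascr=\varphi_*\Omega^\bullet_X$. This is a sheaf of dg $\Oscr_{X'}$-algebras
with locally free terms. The inverse Cartier operator identifies
$\Omega^*_{X'}$ with its cohomology algebra. The next lemma and proposition are
contained in~\cite[Theorem~A and Proposition~6.1]{ishizuka-yoshikawa}. The
lemma is proved there with the de Rham stack,
following~\cite{petrov-decomposition}. We give a version of the argument which
uses only divided powers.

\begin{lemma}\label{lem:split}
    If the unit $\Oscr_{X'}\rightarrow\Ascr$ has a retraction in the derived
    category $\D(X')$, then $\Ascr\we\bigoplus_i\Omega^i_{X'}[-i]$ in $\D(X')$.
\end{lemma}

\begin{proof}
    Let $\Pscr$ be the divided power envelope of the diagonal in $X\times_kX$.
    Choose local coordinates $z_1,\ldots,z_N$ on $X$, write $z_i'$ for the
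    corresponding coordinates on $X'$, and set $\xi_i=1\otimes z_i-z_i\otimes 1$.
    Then, $\Pscr$ is the divided power polynomial algebra over $\Oscr_X$ on the
    $\xi_i$. It is free over its subalgebra
    $$\Oscr_{X\times_{X'}X}=\Oscr_X[\xi_1,\ldots,\xi_N]/(\xi_1^p,\ldots,\xi_N^p),$$
    with basis the monomials $\prod_i\xi_i^{[pj_i]}$.

    The algebra $\Pscr$ has its usual integrable connection $\nabla$ on
    $X\times_kX$. The $p$-curvature of $\nabla$ along the second factor is a
    globally defined $\Oscr_{X\times_{X'}X}$-linear derivation
    $$\psi:\Pscr\rightarrow\Pscr\otimes_{\Oscr_{X'}}\Omega^1_{X'},\qquad
    \psi(g)=\sum_i\partial_{\xi_i}^p(g)\,dz_i'.$$
    Its components commute with each other and with $\nabla$. Hence,
    $$\mathcal{T}=\left(\Pscr\otimes_{\Oscr_{X\times_kX}}\Omega^*_{X\times_kX}
    \right)\otimes_{\Oscr_{X'}}\Omega^*_{X'}$$
    is a dg $\Oscr_{X'}$-algebra with total differential $\nabla+\psi$. There
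    are maps of dg algebras
    $$(\Omega^*_{X'},0)\longrightarrow\mathcal{T}\longleftarrow
    \Ascr\otimes_{\Oscr_{X'}}\Ascr.$$
    Since $\partial_{\xi_i}^p(\xi_i^{[pj]})=\xi_i^{[p(j-1)]}$, the complex
    $(\Pscr\otimes\Omega^*_{X'},\psi)$ is a resolution of
    $\Oscr_{X\times_{X'}X}$. So the right-hand map is a quasi-isomorphism. We
    obtain a morphism
    $$\theta:\bigoplus_i\Omega^i_{X'}[-i]\rightarrow
    \Ascr\otimes_{\Oscr_{X'}}\Ascr$$
    in $\D(X')$. On cohomology sheaves it is a map of algebras
    $\Omega^*_{X'}\rightarrow\Omega^*_{X'}\otimes\Omega^*_{X'}$.

    The total differential of $\xi_i^{[p]}$ is $-\xi_i^{p-1}d\xi_i+dz_i'$. By
    the additivity of the inverse Cartier operator, it follows that
    $$\theta(dz_i')=[\xi_i^{p-1}d\xi_i]=1\otimes dz_i'-dz_i'\otimes 1.$$
    A retraction $\sigma:\Ascr\rightarrow\Oscr_{X'}$ is the identity on the
    cohomology sheaf of degree $0$ and is zero on the others. Therefore,
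    $(\sigma\otimes 1)\circ\theta$ induces the identity of $\Omega^*_{X'}$ on
    cohomology sheaves, and it is the desired equivalence.
\end{proof}

The use of duality to split off the end of the de Rham complex goes back
to~\cite[Corollaire~2.3]{deligne-illusie}.

\begin{proposition}\label{prop:duality}
    Let $X$ be a smooth projective variety over $k$ with
    $\omega_X\iso\Oscr_X$. If~\eqref{eq:hdr} degenerates at the $\E_1$-page,
    then $\H^i(X,\Lscr)=0$ for all $i>0$ and all ample line bundles $\Lscr$.
\end{proposition}

\begin{proof}
    Let $N=\dim X$. The $\E_2$-page of the conjugate spectral sequence
    $$\E_2^{i,j}=\H^i(X',\Omega^j_{X'})\Rightarrow\H^{i+j}(X',\Ascr)
    =\H^{i+j}_{\dR}(X/k)$$
    has the same total dimension as the $\E_1$-page of~\eqref{eq:hdr}, and the
    two abutments agree. So the conjugate spectral sequence also degenerates.
    In particular, the map $\H^N(X',\Oscr_{X'})\rightarrow\H^N(X',\Ascr)$ is
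    injective. Since $\omega_{X'}$ is trivial, its Serre dual is
    $$\Hom_{\D(X')}(\Ascr,\Oscr_{X'})\rightarrow
    \Hom_{\D(X')}(\Oscr_{X'},\Oscr_{X'}),$$
    which is thus surjective. A preimage of the identity is a retraction of the
    unit, and Lemma~\ref{lem:split} applies.

    We finish with Raynaud's argument from~\cite[Section~2]{deligne-illusie}.
    Let $\Lscr'$ be the line bundle on $X'$ corresponding to $\Lscr$, so that
    $\varphi^*\Lscr'\iso\Lscr^p$. The decomposition of $\Ascr$ and the stupid
    filtration on $\Ascr\otimes\Lscr'^{-1}$ give
    $$\sum_{i+j=q}\dim_k\H^j(X,\Omega^i_X\otimes\Lscr^{-1})
    =\dim_k\H^q(X',\Ascr\otimes\Lscr'^{-1})
    \leq\sum_{i+j=q}\dim_k\H^j(X,\Omega^i_X\otimes\Lscr^{-p}).$$
    We may repeat this with $\Lscr^p$ in place of $\Lscr$, and so on. For
    $q<N$, the right side is eventually zero by Serre vanishing and duality.
    Hence, $\H^q(X,\Lscr^{-1})=0$ for $q<N$, which is dual to the assertion.
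\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    We prove the second statement first. Let $F$ be a variety of lines of type
    $(d,n)$ with $d\geq 2p$, $p\nmid d+1$, and $n+1=\binom{d+1}{2}$. It is
    liftable, and by Proposition~\ref{prop:geometry} it is a simply connected
    Calabi-Yau variety of dimension $d^2-5$ and Picard number $1$. Since
    $d\geq 4$, we have $n\geq d+3$. Theorem~\ref{thm:kodaira} with $a=1$ gives
    $\H^1(F,\Oscr_F(d-p))\neq 0$. By Proposition~\ref{prop:duality}, the
    spectral sequence does not degenerate.

    For the first statement, write $N=4p^2-5+m$ with $m\geq 0$. Take $d=2p$ and
    $n+1=\binom{d+1}{2}+m$. Let $F$ be a variety of lines of type $(d,n)$ and
    let $X\subseteq F$ be a linear section of codimension $m$. Again, $X$ is a
    liftable, simply connected Calabi-Yau variety of Picard number $1$, and it
    has dimension $N$. By Proposition~\ref{prop:duality}, it is enough to show
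    that $\H^1(X,\Oscr_X(p))\neq 0$.

    Theorem~\ref{thm:kodaira} gives $\H^1(F,\Oscr_F(p))\neq 0$. By the Koszul
    resolution of $\Oscr_X$ on $F$, this group injects into
    $\H^1(X,\Oscr_X(p))$ provided that $\H^s(F,\Oscr_F(p-s))=0$ for
    $1\leq s\leq m$. By~\eqref{eq:koszul}, it suffices in turn that
    $$\H^{s+j}(G,\Lambda^j\Escr^\vee(p-s))=0\qquad
    \text{for $1\leq s\leq m$ and $0\leq j\leq d+1$.}$$
    Note that $s+j\leq m+d+1\leq n-2$, because $\binom{d+1}{2}\geq d+4$. For
    $j=0$, the vanishing is~\eqref{eq:acm}. For $j\geq 1$, the bundle has
    weight $2p(j-1)+2s>0$, and Lemma~\ref{lem:weight} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fano}]
    Keep the notation $X\subseteq F$ from the second half of the last proof, so
    that $\omega_F\iso\Oscr_F(-m)$ and $\dim F=4p^2-5+2m$. For $m=1$, the
    variety $F$ is a liftable Fano variety of dimension $4p^2-3$. It has Picard
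    number $1$ by Proposition~\ref{prop:geometry}, and it violates Kodaira
    vanishing by Theorem~\ref{thm:kodaira}.

    For $m=2$, let $Z$ be the blow-up of $F$ along $X$. It is a smooth divisor
    of bidegree $(1,1)$ in $F\times\PP^1$. So $\omega_Z\iso\Oscr_Z(-1,-1)$, and
    $Z$ is a Fano variety of dimension $4p^2-1$. It is liftable because the
    pair $(F,X)$ lifts. By the blow-up formulas for Hodge and de Rham
    cohomology (see~\cite[Section~2]{achinger-zdanowicz}), in either theory the
    total dimension of the cohomology of $Z$ is the sum of those for $F$ and
    $X$. The total dimension of Hodge cohomology is at least that of de Rham
    cohomology for $F$, and it is strictly larger for $X$. Hence, it is
    strictly larger for $Z$.
\end{proof}

We do not claim that our dimensions are the smallest possible, and the argument
does not say which differential of~\eqref{eq:hdr} is non-zero.

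\begin{question}
    What is the least dimension of a liftable Calabi-Yau variety for
    which~\eqref{eq:hdr} does not degenerate? By~\cite{deligne-illusie} and
    Theorem~\ref{thm:main}, it lies between $p+1$ and $4p^2-5$.
\end{question}

We close with a consequence for formal groups. It applies to every smooth member
of the family, including the general one.

\begin{proposition}
    Suppose that $d\geq 2p$, that $p\nmid d+1$, and that
    $n+1=\binom{d+1}{2}$. Then, the Artin-Mazur formal group of every variety
    of lines of type $(d,n)$ has infinite height.
\end{proposition}

\begin{proof}
    A Calabi-Yau variety of finite height is quasi-$F$-split
    by~\cite{yobuko}. The Hodge-de Rham spectral sequence of a smooth
    projective quasi-$F$-split variety degenerates at the $\E_1$-page
    by~\cite{petrov-decomposition}. So finite height would contradict
    Theorem~\ref{thm:main}.
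\end{proof}

\end{document}
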